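# Simplicity of the Quantum Reduction for Affine Superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum reduction of the simple affine vertex algebra $L_k(\mathfrak g)$ is zero or simple, for every basic simple Lie superalgebra $\mathfrak g$, every good pair $(x,f)$ and every level $k$. More precisely, the reduction carries the Jantzen filtration of the vacuum module to that of the universal $W$-algebra, up to a shift. In particular, the Euler–Poincaré formula of Kac, Roan and Wakimoto gives the characters of simple $W$-algebras.

## 0. Introduction

Kac, Roan and Wakimoto [KRW] extended the quantized Drinfeld–Sokolov reduction of [FF, FKW] to Lie superalgebras and to arbitrary even nilpotent elements $f$. They obtained a vertex algebra $W^k(\mathfrak g,x,f)$ and a functor $H$ from $\hat{\mathfrak g}$-modules to modules over it. Their Theorem 3.1 computes the Euler–Poincaré character of $H(M)$, assuming that the character of $M$ has a meromorphic continuation. To obtain irreducible characters from it, they conjectured that $H(M)$ is zero or irreducible when $M$ is admissible (Conjecture 3.3B).

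For the vacuum module this is expected at every level: $H(L_k(\mathfrak g))$ should be zero or the simple quotient of $W^k(\mathfrak g,x,f)$ (see [KW2, A4]). Arakawa proved this for minimal $f$, superalgebras included [A1]. The principal case for Lie algebras is treated in [A2, D], and further cases, in type $A$ or at admissible levels, in [A3, AvE]. For general $f$ the statement still appears as a conjecture in [SYZ, AY], even for Lie algebras.

In the present paper we prove it for all basic simple Lie superalgebras, all good pairs and all $k\in\mathbb C$, including the critical level (Theorem 4.2). We do not settle Conjecture 3.3B for highest weights other than the vacuum weight.

In Section 2 we show that the cohomology of a module in the Kazhdan–Lusztig category is concentrated in degree $0$. For Lie algebras this is a theorem of Arakawa [A4], from which we deduce the super case. We then prove the character formula of [KRW] for finitely generated modules of this category, without the analytic assumption.

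Section 3 contains the main step. Let $V'$ be the dual of the vacuum module. We show that $H(V')$ is spanned by the images of the modes of any nonzero homogeneous element of $W^k(\mathfrak g,x,f)$. For this we present $V'$ as a quotient of the algebra of chiral differential operators on the supergroup. For groups, this algebra is due to [GMS, AG]. Its reduction is Arakawa's equivariant $W$-algebra, whose simplicity for Lie algebras is stated in [A5]. We prove the form of simplicity that we need directly, using functions invariant under $\mathfrak g_{>0}$.

In Section 4 we deform the level and compare the two Jantzen filtrations, which gives the main theorem. In Section 5 we deduce, for Lie algebras, a sum formula and a simplicity criterion for every universal $W$-algebra. The Jantzen filtration was used to study reductions by Gorelik and Kac [GK] for minimal $f$, and by Adamović, Dai and Sun [ADS], who prove for Lie algebras an estimate similar to our Lemma 2.3.

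The ground field is $\mathbb C$. Vertex algebras, brackets, symmetric algebras and exterior algebras are understood in the super sense, and $\pm$ denotes a sign determined by parities.

## 1. An Overview of the Quantum Reduction

### 1.1. The complex

Let $\mathfrak g$ be a basic simple Lie superalgebra, possibly a Lie algebra. Thus $\mathfrak g_{\bar0}$ is reductive and $\mathfrak g$ has a non-degenerate even invariant form $(.|.)$.

Let $(x,f)$ be a *good pair* of even elements. This means that $\operatorname{ad}x$ defines a gradation $\mathfrak g=\bigoplus_{j\in\frac12\mathbb Z}\mathfrak g_j$, that $f\in\mathfrak g_{-1}$, and that $\operatorname{ad}f:\mathfrak g_j\to\mathfrak g_{j-1}$ is injective for $j\ge\frac12$ and surjective for $j\le\frac12$.

By the graded Jacobson–Morozov theorem there is an $s\ell_2$-triple $(e,x_0,f)$ with $e\in\mathfrak g_1$, $x_0\in\mathfrak g_0$ and $[x_0,f]=-f$. The element $h_0=x-x_0$ centralizes it. Choose a maximal ad-diagonalizable subalgebra $\mathfrak h^f\ni h_0$ of the centralizer $\mathfrak g_0^f$, and a Cartan subalgebra $\mathfrak h$ containing $\mathfrak h^f$ and $x$. Put $\mathfrak n=\mathfrak g_{>0}$. Choose a basis $\{u_\alpha\}_{\alpha\in S}$ of $\mathfrak n$ consisting of root vectors, and let $S'\subset S$ index those lying in $\mathfrak g_{1/2}$.

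Let $\mathrm{KL}_k$ be the category of $\mathbb Z$-graded $\hat{\mathfrak g}$-modules of level $k$, with $\deg at^m=-m$, on which $\mathfrak h$ is diagonalizable and $\mathfrak g[t]$ is locally finite. It contains the universal affine vertex algebra $V=V^k(\mathfrak g)$ and its simple graded quotient $L_k(\mathfrak g)$.

The complex of [KRW] is $C(M)=M\otimes F^{\rm ch}\otimes F^{\rm ne}$. Here $F^{\rm ch}$ is generated by the charged ghosts $\varphi_\alpha,\varphi^*_\alpha$ $(\alpha\in S)$, and $F^{\rm ne}$ by the neutral ghosts $\Phi_\alpha$ $(\alpha\in S')$, with dual basis $\Phi^\alpha$. It is the semi-infinite cohomology complex of $L\mathfrak n=\mathfrak n[t,t^{-1}]$ with coefficients in $M\otimes F^{\rm ne}$. The current $u_\alpha(z)$ acts on $F^{\rm ne}$ by $(f|u_\alpha)\pm\Phi_\alpha(z)$, where $\Phi_\alpha=0$ for $\alpha\notin S'$.

We give $\varphi^*_\alpha$ cohomological degree $1$, denote the differential by $d$, and write $H^j(M)$ for the cohomology. Put
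$$H(M)=H^0(M),\qquad W=W^k(\mathfrak g,x,f)=H(V).$$

The complex is graded by $\mathfrak h^f$ and by the *weight* $\Delta$. On $M$ the weight is the degree minus the eigenvalue of $x$. The ghosts $\varphi_\alpha,\varphi_\alpha^*,\Phi_\alpha$ have weights $1-\alpha(x),\ \alpha(x),\ \frac12$. Inequalities between weights refer to real parts.

### 1.2. Results that we use

Let $J^{(v)}$ denote the current $v$ plus its charged ghost correction, as in [KRW, §2.4].

**Proposition 1.1** [KW1, §4].

(a) *The fields $J^{(v)}$ $(v\in\mathfrak g_{\le0})$, $\varphi^*_\alpha$, $\Phi_\alpha$ and $1$ close under the $\lambda$-bracket. They freely generate a $d$-stable subalgebra $C^-$ of $C(V)$.*

(b) *For each generator $a$, the element $da-d_1a$ is a combination of derivatives of generators and normally ordered products of two generators, where*
$$d_1J^{(v)}=\sum_\alpha([f,v]|u_\alpha)\varphi^*_\alpha,\qquad d_1\Phi^\alpha=\varphi^*_\alpha,\qquad d_1\varphi^*_\alpha=0.$$

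(c) *One has $H^j(V)=0$ for $j\neq0$, and $W$ is the kernel of $d$ on the part of $C^-$ of degree $0$. It is freely generated by fields $J^{\{a\}}$ of weight $1+j$, where $a$ runs through bases of the spaces $\mathfrak g^f_{-j}$. Each $J^{\{a\}}$ has the same $\mathfrak h^f$-weight as $a$.*

The proof in [KW1] applies without change when the level lies in a commutative $\mathbb C$-algebra.

**Theorem 1.1** [A4, §4]. *If $\mathfrak g$ is a simple Lie algebra, then $H^j(M)=0$ for all $j\ne0$, $k\in\mathbb C$ and $M\in\mathrm{KL}_k$.*

We also use a standard fact about a vertex algebra $A$ and an element $w\in A$ of definite parity. The submodule generated by $w$ is spanned by the vectors $a_{(n)}w$ [DM, Proposition 4.1]. Hence, by skew-symmetry,
$$\text{the ideal generated by }w\text{ is }\operatorname{span}\{w_{(n)}a\mid a\in A,\ n\in\mathbb Z\}.\tag{1.1}$$

### 1.3. A choice of the energy-momentum field

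Let $k\ne-h^\vee$, and let $L$ be the energy-momentum field of [KRW, §2.2]. Put $L'=L-\partial J^{\{h_0\}}$, and let $W[n]$ be the eigenspaces of $L'_0$.

**Lemma 1.1.** *One has $W=\bigoplus_{n\geq0}W[n]$, with $\dim W[n]<\infty$, $W[0]=\mathbb C|0\rangle$ and $L'_1W[1]=0$.*

*Proof.* If $a\in\mathfrak g^f$ and $[x_0,a]=-ja$, then $j\geq0$ and $J^{\{a\}}\in W[1+j]$. So only the last assertion needs proof. The space $W[1]$ is spanned by the $J^{\{a\}}$ with $a$ centralizing the triple, and we may assume $a$ even. Then $a\in\mathfrak g_0$ and $(a|x)=(a|h_0)$. By [KRW, Theorem 2.4(b),(c)], $L'_1J^{\{a\}}=2c|0\rangle$, where
$$c=\tfrac12\operatorname{str}_{\mathfrak n}(\operatorname{ad}a)-h^\vee(a|h_0)+\big(\operatorname{str}_{\mathfrak n}-\tfrac12\operatorname{str}_{\mathfrak g_{1/2}}\big)(\operatorname{ad}h_0\operatorname{ad}a).$$

Let $\tau_{j,\eta}$ be the supertrace of $a$ on the multiplicity space of the $(2j+1)$-dimensional $s\ell_2$-module on which $h_0=\eta$. Invariance of the form gives $\tau_{j,-\eta}=-\tau_{j,\eta}$. Since the pair is good, $|\eta|\le j$, and therefore such a module contributes $j+\eta$ to $\dim\mathfrak n-\frac12\dim\mathfrak g_{1/2}$.

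Moreover $2h^\vee(a|h_0)=\operatorname{str}_{\mathfrak g}(\operatorname{ad}a\operatorname{ad}h_0)$. Also $\operatorname{str}_{\mathfrak g_{1/2}}\operatorname{ad}a=0$, because $a$ preserves the non-degenerate form $(f|[.,.])$ on $\mathfrak g_{1/2}$. Hence
$$c=\sum\tau_{j,\eta}\Big(\frac{j+\eta}2-\frac{\eta(2j+1)}2+\eta(j+\eta)\Big)=\sum\tau_{j,\eta}\Big(\frac j2+\eta^2\Big)=0.\qquad\square$$

## 2. Vanishing of Cohomology and Character Formulas

### 2.1. Comparison with Lie superalgebra homology

Put
$$\mathfrak n^-=\mathfrak n\otimes t^{-1}\mathbb C[t^{-1}],\qquad \mathfrak a=\mathfrak g_{\ge1}\otimes t^{-1}\mathbb C[t^{-1}],\qquad\chi(ut^{-m})=\delta_{m,1}(f|u).$$
For $\mathfrak b=\mathfrak a$ or $\mathfrak a_{\bar0}$ we abbreviate $H_i(\mathfrak b,M\otimes\mathbb C_\chi)$ to $H_i(\mathfrak b,M)$.

Let $\mathcal P$ be the dual of $U(L\mathfrak n)/\mathfrak n^-U(L\mathfrak n)\cong U(\mathfrak n[t])$, graded by the degree and by $x$. It is a restricted $L\mathfrak n$-module. Its weight spaces are finite-dimensional, and all its weights are positive apart from that of the constants.

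**Lemma 2.1.** *For $M\in\mathrm{KL}_k$ there are isomorphisms of graded spaces*
$$H_{-j}(\mathfrak a,M)\cong H^j(M)\otimes\mathcal P.$$
*In particular $H^j(M)=0$ for $j>0$.*

*Proof.* For a restricted $L\mathfrak n$-module $P$, let $C(M)\otimes P$ carry the semi-infinite differential
$$d+\sum_{\alpha,n}\pm\varphi^*_{\alpha(n)}\otimes u_\alpha t^{-n-1}.\tag{2.1}$$
We compute the cohomology of $C(M)\otimes\mathcal P$ in two ways.

*Step 1.* This is a double complex, combining the homology differential of $\mathfrak n^-$ with the cohomology differential of $\mathfrak n[t]$. The columns compute $H^\bullet(\mathfrak n[t],Z\otimes\mathcal P)$, where $Z=M\otimes F^{\rm ne}\otimes\bigwedge\mathfrak n^-$. Since $Z$ is a union of finite-dimensional nilpotent $\mathfrak n[t]$-modules, this cohomology is $Z$, placed in degree $0$.

Consider the map of complexes $C(M)\otimes\mathcal P\to Z$ which kills all monomials containing some $\varphi^*$ and evaluates $\mathcal P$ at $1$. It is surjective, and its kernel has exact columns. The kernel is therefore acyclic: from a cocycle one removes, repeatedly, the component with the largest number of $\varphi^*$.

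Now $Z$ is the homology complex of $\mathfrak n^-$ with coefficients in $M\otimes F^{\rm ne}$, and the $\mathfrak n^-$-module $F^{\rm ne}$ is induced from the $\mathfrak a$-module $\mathbb C_\chi$. By Shapiro's lemma, $H^j(C(M)\otimes\mathcal P)=H_{-j}(\mathfrak a,M)$.

*Step 2.* We construct an auxiliary complex. Write the generators of $C^-$ as $a(z)=\sum a_nz^{-n-\Delta_a}$. Here $\Delta_a\ge\frac12$. Their modes, together with $1$, span a Lie superalgebra. For $N\ge1$ the modes $a_n$ with $n\ge N\Delta_a$ span a subalgebra $\mathfrak l_N$. Let $\mathcal U_N$ be the $C^-$-module induced from a vector $\mathbf 1$ killed by $\mathfrak l_N$.

We have $(da)_n\mathbf 1=0$ for $n\ge N\Delta_a$. Indeed, in each quadratic term one of the two factors lies in $\mathfrak l_N$, and so does their commutator. The linear terms also lie in $\mathfrak l_N$. So $\mathcal U_N$ is a complex with $d\mathbf 1=0$ and $[d,a_n]=(da)_n$.

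Filter $\mathcal U_N$ by giving $a_n$ the size $\Delta_a-\frac14>0$, as in the proof of Proposition 1.1. Commutators and the terms of $d-d_1$ lower the size. The associated graded complex is thus the symmetric algebra on the modes $a_n$ with $n<N\Delta_a$, with the linear differential $d_1$. Since the pair is good, $d_1$ maps onto the span of the $\varphi^*$-modes. Hence $H^j(\mathcal U_N)=0$ for $j\neq0$.

*Step 3.* Let $\mathcal P_p\subset\mathcal P$, for $p\in\frac12\mathbb Z_+$, be the sum of the eigenspaces of $x$ with eigenvalue $\ge-p$. Then $L\mathfrak n\cdot\mathcal P_p\subset\mathcal P_{p-1/2}$. Give $\mathcal U_N\otimes\mathcal P_p$ the differential (2.1). By Step 2 and induction on $p$, its first cohomology vanishes. So every $\psi\in\mathcal P_p$ gives a cocycle in $\mathbf 1\otimes\psi+\mathcal U_N\otimes\mathcal P_{p-1/2}$.

A cocycle $z\in C(M)$ is killed by some $\mathfrak l_N$. The assignment $\mathbf 1\mapsto z$ extends to a map of complexes $\mathcal U_N\to C(M)$ commuting with $C^-$. Hence there is a cocycle in $z\otimes\psi+C(M)\otimes\mathcal P_{p-1/2}$.

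Thus all connecting homomorphisms of the filtration $C(M)\otimes\mathcal P_p$ vanish, and $H^j(C(M)\otimes\mathcal P)\cong H^j(M)\otimes\mathcal P$. $\square$

Apply Lemma 2.1 and Theorem 1.1 to the simple ideals of $\mathfrak g_{\bar0}$, one after another. For every module $M$ of the Kazhdan–Lusztig category of $\hat{\mathfrak g}_{\bar0}$ we obtain
$$H_i(\mathfrak a_{\bar0},M)=0\quad\text{for }i>0.\tag{2.2}$$

### 2.2. The vanishing theorem

Let $M\in\mathrm{KL}_k$ be generated by a finite-dimensional graded $\mathfrak g[t]$-submodule $E$. Let $\Gamma^\ell M$ be the span of the vectors
$$a_1t^{-m_1-1}\cdots a_rt^{-m_r-1}v,\qquad v\in E,\quad m_i\geq0,\quad\deg v+\textstyle\sum m_i\ge\ell.$$
Then $\operatorname{gr}M$ is a module over $\mathcal S=S(\mathfrak g\otimes t^{-1}\mathbb C[t^{-1}])$. Each $\operatorname{gr}^\ell M$ is finitely generated over $\mathcal S_0=S(\mathfrak g_{\bar0}t^{-1})$. The algebra $\mathfrak g[t]$ acts on $\operatorname{gr}M$, with
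$$[vt^r,ut^{-m-1}]=[v,u]t^{r-m-1}\ \ (r\le m),\qquad [vt^r,ut^{-m-1}]=0\ \ (r>m).$$

Filter the homology complex $Y(\mathfrak b)=M\otimes\bigwedge\mathfrak b$ by giving $ut^{-m-1}\in\mathfrak b$ filtration degree $m$. Then $\operatorname{gr}Y(\mathfrak b)$ is the Koszul complex of the elements $y=u_\alpha t^{-m-1}+\chi(u_\alpha t^{-m-1})$, where $u_\alpha t^{-m-1}\in\mathfrak b$. The next lemma is a super version of an argument of [G, A4].

**Lemma 2.2.** *For $\mathfrak b=\mathfrak a$ and $\mathfrak b=\mathfrak a_{\bar0}$ one has $H_i(\operatorname{gr}Y(\mathfrak b))=0$ for $i>0$. Moreover*
$$\operatorname{ch}H_0(\operatorname{gr}Y(\mathfrak a_{\bar0}))=\operatorname{ch}S(\mathfrak a_{\bar1})\cdot\operatorname{ch}H_0(\operatorname{gr}Y(\mathfrak a)).$$

*Proof.* Let $\mathfrak m\subset\mathcal S_0$ be the maximal ideal generated by the elements $at^{-1}+(f|a)$. Each filtration component of the homology is a finitely generated $\Delta$-graded module over $S((\mathfrak g_{\bar0})_{\le1/2}\,t^{-1})$. The variables of this ring have positive weights and generate the image of $\mathfrak m$. So vanishing can be checked after localizing at $\mathfrak m$.

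Fix $N$, and list the elements $y$ with $m\le N$ as $y_1,y_2,\dots$, the even ones first. Since $\operatorname{ad}f$ is injective on $\mathfrak g_{\ge1}$, there are $v_\alpha\in\mathfrak g_{\le0}$ with $(f|[v_\alpha,u_\beta])=\delta_{\alpha\beta}$ for $u_\alpha,u_\beta\in\mathfrak g_{\geq1}$. The matrix $\big([v_\alpha t^r,u_\beta t^{-m-1}]\big)_{r,m\le N}$ is block triangular. Its diagonal blocks equal $-1$ modulo $\mathfrak m$ and odd elements, so it is invertible over $\mathcal S_{\mathfrak m}$. Hence there are operators $\nabla_i$ on $(\operatorname{gr}M)_{\mathfrak m}$ with $[\nabla_i,y_j]=\delta_{ij}$.

The operator $\nabla_i$ acts on $\bar M=(\operatorname{gr}M)_{\mathfrak m}/(y_1,\dots,y_{i-1})$. If $y_i$ is odd, it follows that $\ker y_i=\operatorname{im}y_i$ on $\bar M$. If $y_i$ is even and $y_iv=0$, then $y_i^r\nabla_i^rv=(-1)^rr!\,v$, so $v\in\bigcap_ry_i^r\bar M$. This intersection is zero, by the gradation if $m>0$ and by Krull's theorem if $m=0$.

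Thus the sequence is regular, and we let $N\to\infty$. The equality $\ker y_i=\operatorname{im}y_i$ also holds before localization, by the first paragraph. It shows that each odd $y_i$ contributes the factor $\operatorname{ch}S(\mathbb Cy_i)$ to the character. $\square$

**Theorem 2.1.** *One has $H^j(M)=0$ for all $j\ne0$, $k\in\mathbb C$ and $M\in\mathrm{KL}_k$. In particular, $H$ is exact on $\mathrm{KL}_k$.*

*Proof.* By Lemma 2.1 it suffices to prove that $H_i(\mathfrak a,M)=0$ for $i>0$. We may take $M$ finitely generated. Put $Y^0=Y(\mathfrak a_{\bar0})$ and $Y=Y(\mathfrak a)$, and let a subscript $n$ denote the part of weight $n$. By Lemma 2.2, the complexes $Y^0/\Gamma^\ell Y^0$ and $Y/\Gamma^\ell Y$ have no homology in positive degrees. It remains to control $\Gamma^\ell$ for large $\ell$.

Order the monomials with the factors from $\mathfrak a_{\bar0}$ on the left. The image of $\Gamma^\ell M$ in $H_0(Y^0)$ is then spanned by the monomials of filtration degree $\ge\ell$ that have no such factors. Their even variables have positive weight, and only finitely many of their odd variables have non-positive weight. So only finitely many of these monomials have weight $\le n$.

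Consequently the image of $\Gamma^\ell M_n$ in $H_0(Y^0)$ vanishes for $\ell\gg0$, and it vanishes for all $\ell$ if $n\ll0$. By (2.2) and the long exact sequence,
$$\Gamma^\ell Y^0_n\text{ is acyclic for }\ell\gg0,\text{ and for all }\ell\text{ if }n\ll0.\tag{2.3}$$

Now write $Y=\bigoplus_\sigma Y^0\otimes\sigma$, where $\sigma$ runs through the monomials of $\bigwedge\mathfrak a_{\bar1}$. To compute $H_i$ we may pass to the subcomplex in which $\sigma$ has at most $i+1$ factors. Apart from the differential of $Y^0$, every term of the differential either lowers the number of factors of $\sigma$, or preserves it and raises the eigenvalue of $x$ on $\sigma$. So the relevant subcomplex of $\Gamma^\ell Y_n$ has a finite filtration whose quotients are direct sums of the complexes
$$\Gamma^{\ell-\ell_\sigma}Y^0_{n-\Delta_\sigma}\otimes\sigma ,$$
where $\ell_\sigma$ and $\Delta_\sigma$ are the filtration degree and the weight of $\sigma$.

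Only finitely many of these $\sigma$ have weight below a given bound. By (2.3), all these complexes are acyclic for $\ell\gg0$. Hence $H_i(Y_n)=H_i(Y_n/\Gamma^\ell Y_n)$ for $\ell\gg0$, and this vanishes for $i>0$. $\square$

The case $i=0$ of this argument shows that $H_0(Y)$ and $H_0(Y^0)$ have the same characters as their graded analogues. By Lemmas 2.1 and 2.2, for finitely generated $M$,
$$\operatorname{ch}H_0(\mathfrak a_{\bar0},M)=\operatorname{ch}S(\mathfrak a_{\bar1})\cdot\operatorname{ch}\mathcal P\cdot\operatorname{ch}H(M).\tag{2.4}$$

### 2.3. The character of $H(M)$

Write $\operatorname{ch}M=\sum\dim M_{r,\mu}\,q^re^\mu$, where $r$ is the degree and $\mu\in\mathfrak h^*$. Put
$$\mathcal N(M)=\operatorname{ch}M\big/\operatorname{ch}S(\mathfrak g_{\bar0}\otimes t^{-1}\mathbb C[t^{-1}]),\qquad \operatorname{sp}(q^re^\mu)=q^{r-\mu(x)}e^{\mu|_{\mathfrak h^f}}.$$
Let $Z_0=\operatorname{sp}\operatorname{ch}S\big((\mathfrak g_{\bar0})_{\le1/2}\otimes t^{-1}\mathbb C[t^{-1}]\big)$.

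**Lemma 2.3.** *Let $M\in\mathrm{KL}_k$ be finitely generated. There is a constant $c'$ such that every graded $\hat{\mathfrak g}_{\bar0}$-subquotient $M'$ of $M$ has the following properties.*

(a) *If $M'$ has lowest degree $r$, all weights of $H_0(\mathfrak a_{\bar0},M')$ are $\ge r/2-c'$.*

(b) *Every monomial $q^re^\mu$ of $\mathcal N(M')$ satisfies $r-\mu(x)\ge r/2-c'$, and*
$$\operatorname{ch}H_0(\mathfrak a_{\bar0},M')=Z_0\operatorname{sp}\mathcal N(M').$$

*Proof.* We may assume that all degrees are non-negative. Fix a Hermitian norm on $\mathfrak h^*$ for which the simple ideals and the center of $\mathfrak g_{\bar0}$ are orthogonal, and which is given by the Killing form on the real weights of each simple ideal. Call a $\hat{\mathfrak g}_{\bar0}$-module *$c$-bounded* if the lowest degree $r$ and the highest weight $\mu$ of each of its irreducible subquotients satisfy
$$|\mu+\rho_{\bar0}|^2\le c(r+1).\tag{2.5}$$

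Consider a Weyl module of $\hat{\mathfrak g}_{\bar0}$, that is, a module induced from an irreducible finite-dimensional $\mathfrak g_{\bar0}$-module, called its top. It is a tensor product over the simple ideals and the center. In the factor attached to a simple ideal, the Casimir operator shows that $|\mu+\rho_{\bar0}|^2$ changes, on passing to a subquotient, by a fixed multiple of the change in degree. The central part of $\mu$ does not change. So, for $c$ large, a Weyl module whose top satisfies (2.5) is $c$-bounded.

The module $M$ is a quotient of the $\hat{\mathfrak g}$-module induced from $E$. The latter has a filtration by Weyl modules of $\hat{\mathfrak g}_{\bar0}$, with tops coming from $S(\mathfrak g_{\bar1}\otimes t^{-1}\mathbb C[t^{-1}])\otimes E$. A nonzero product of $p$ odd variables has degree at least $\mathrm{const}\cdot p^2$ and an $\mathfrak h$-weight of norm $O(p)$. Hence $M$ is $c$-bounded for some $c$.

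Let $M'$ be any $c$-bounded module with finite-dimensional graded components. It is generated over $U(\mathfrak g_{\bar0}\otimes t^{-1}\mathbb C[t^{-1}])$ by lifts of the tops of its irreducible subquotients. By (2.5), such a top in degree $r$ has weights $\ge r/2-c'$. The variables outside $\mathfrak a_{\bar0}$ have positive weight, so (a) follows from the PBW theorem.

Assertion (b) holds for Weyl modules, again by PBW. In general, map the module induced from the lowest component of $M'$ to $M'$. The kernel and the cokernel are $c$-bounded and start in higher degrees. Iterating, we write $M'$ in the Grothendieck group as a combination of $c$-bounded Weyl modules and of $c$-bounded modules starting in arbitrarily high degree. Now (b) follows from (2.2) and (a). $\square$

Applying (2.4) and Lemma 2.3(b) to $M$ and to $V$, we obtain the following.

**Theorem 2.2.** *If $M\in\mathrm{KL}_k$ is finitely generated, then $H(M)$ has finite-dimensional weight spaces, and*
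$$\operatorname{sp}\mathcal N(V)\cdot\operatorname{ch}H(M)=\operatorname{sp}\mathcal N(M)\cdot\operatorname{ch}W.\tag{2.6}$$

This is formula (3.3) of [KRW], up to the power of $q$ relating $\Delta$ to $L_0$. It now describes the single module $H^0(M)$.

## 3. Reduction of the Dual Vacuum Module

### 3.1. Functions on the supergroup

Let $\mathcal O$ be the space of matrix coefficients $c_{\xi,u}(X)=\xi(Xu)$, $X\in U(\mathfrak g[t])$, of the finite-dimensional graded $\mathfrak g[t]$-modules on which $\mathfrak h$ is diagonalizable with weights in the root lattice. It is a graded commutative Hopf superalgebra, the algebra of functions on the arc group.

It carries two commuting actions of $\mathfrak g[t]$. The *first* is $a\,c_{\xi,u}=\pm c_{\xi,au}$, and the *second* is through $\xi$. Unless stated otherwise we use the first. The transpose $\partial$ of $d/dt$ is a derivation of $\mathcal O$, and $[\partial,at^n]=-n\,at^{n-1}$.

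The part $\mathcal O_0$ of degree $0$ is the space of invariants of $t\mathfrak g[t]$ for either action. It consists of the matrix coefficients of the category $\mathcal F$ of finite-dimensional $\mathfrak g$-modules satisfying the same condition on $\mathfrak h$. For dual bases $u_b,\xi_a$ of a module in $\mathcal F$, the antipode shows that
$$\text{the matrix }(c_{\xi_a,u_b})\text{ is invertible over }\mathcal O_0.\tag{3.1}$$

**Lemma 3.1.** *There are modules $U,U'\in\mathcal F$ and even vectors $u\in U$, $u'\in U'$ such that:*

(a) *$\mathfrak nu=0$, and $v\mapsto vu$ is injective on $\mathfrak g_{\le0}$;*

(b) *$\mathfrak g_{\ge1}u'=0$, $\ \mathfrak n\,\mathfrak g_{1/2}u'=0$, and $a\mapsto au'$ is injective on $\mathfrak g_{1/2}$.*

*Proof.* Let $\mathfrak n'\subset\mathfrak g$ be the common annihilator of the spaces of invariants $U^{\mathfrak n}$, $U\in\mathcal F$. It contains $\mathfrak n$ and is stable under $\operatorname{ad}\mathfrak g_{\ge0}$. Suppose that $\mathfrak n'\neq\mathfrak n$. Then $\mathfrak n'$ contains a nonzero $\mathfrak h$-weight vector in $\mathfrak g_{\le0}$. If this is a root vector, we bracket it with an opposite root vector. In either case $\mathfrak n'$ contains a nonzero $h\in\mathfrak h$.

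Choose positive roots containing those of $\mathfrak n$. Let $\lambda$ be a $\mathfrak g_{\bar0}$-dominant element of the root lattice, and induce the corresponding irreducible $\mathfrak g_{\bar0}$-module to $\mathfrak g$. The induced module lies in $\mathcal F$ and has a highest weight vector of weight $\lambda+2\rho_{\bar1}$. These weights span $\mathfrak h^*$, so $h=0$, a contradiction. Thus $\mathfrak n'=\mathfrak n$, and a finite direct sum gives (a).

For (b), take $u'=\bigoplus_iy_iu$, where $y_i$ is a basis of $\mathfrak g_{-1/2}$, changing the parity of summands where necessary. For $a\in\mathfrak n$ we have $ay_iu=[a,y_i]u$, which gives the two vanishing statements. If $a\in\mathfrak g_{1/2}$ kills $u'$, then $[a,y_i]=0$ for all $i$, by (a). Hence $(a|y_i)=2(x|[a,y_i])=0$ for all $i$, and $a=0$. $\square$

### 3.2. Chiral differential operators

Regard $(\mathcal O,\partial)$ as a commutative vertex algebra. Extend the $\lambda$-bracket of the currents by
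$$[a_\lambda\psi]=\sum_{n\ge0}\frac{\lambda^n}{n!}(at^n)\psi,\qquad[\psi_\lambda\psi']=0\qquad(\psi,\psi'\in\mathcal O).$$
The resulting Lie superalgebra of modes has a subalgebra spanned by $\mathfrak g[t]$, the central element $K$ and all the $\psi_{(n)}$. This subalgebra acts on $\mathcal O$, with $K=k$. Let $D$ be the induced module.

By the existence theorem [K, §4.5], $D$ is a vertex algebra containing $V$ and $\mathcal O$. As a $\hat{\mathfrak g}$-module,
$$D=U(\hat{\mathfrak g})\otimes_{U(\mathfrak g[t]+\mathbb CK)}\mathcal O\in\mathrm{KL}_k.$$
The second action of $\mathfrak g[t]$ on $\mathcal O$ extends to an action on $D$ commuting with $\hat{\mathfrak g}$.

**Proposition 3.1.** *If $w\in W$ is nonzero and of definite parity, then $H(D)=\sum_nw_{(n)}H(D)$.*

*Proof.* Let $\mathcal E\subset C(D)$ be the subalgebra generated by $\mathcal O$, the $\Phi_\alpha$, and the $J^{(v)}$ with $v\in\mathfrak g_{\le0}$. Filter it by *order*, the number of factors $J^{(v)}$. By PBW,
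$$\operatorname{gr}\mathcal E=\mathcal O\otimes F^{\rm ne}\otimes S(\mathfrak g_{\le0}\otimes t^{-1}\mathbb C[t^{-1}]).$$

Let $A=\mathcal E\cap\ker d$. It contains $W$, by Proposition 1.1(c). Let $I$ be the ideal of $A$ generated by $w$. By (1.1), $I$ is stable under the second action of $\mathfrak g[t]$. For $\psi\in\mathcal O_0$ we have
$$d\psi=\sum_{\alpha\in S}\pm(u_\alpha\psi)\varphi^*_\alpha.\tag{3.2}$$

*Step 1: $I$ contains a nonzero element of order $0$.* Let $b\in I$ be nonzero of minimal order, with symbol $\sigma$, and suppose that this order is positive. Let $v_i$ be a basis of $\mathfrak g_{\le0}$. Let $m$ be maximal such that $\sigma$ involves some $v_it^{-m-1}$.

Take $\psi=c_{\xi,u}$, with $u$ as in Lemma 3.1(a). Then $\psi\in A$ by (3.2). The operator $\psi_{(m)}$ kills $\mathcal O\otimes F^{\rm ne}$, and
$$[J^{(v)}_{(-r-1)},\psi_{(m)}]=(v\psi)_{(m-r-1)}.$$
So $\psi_{(m)}$ lowers the order, and $\psi_{(m)}b=0$ by minimality. Taking symbols gives
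$$\sum_i\pm\,c_{\xi,v_iu}\,\frac{\partial\sigma}{\partial(v_it^{-m-1})}=0\qquad\text{for all }\xi\in U^*.$$
The vectors $v_iu$ are linearly independent. By (3.1) all these partial derivatives vanish, contrary to the choice of $m$.

*Step 2: $I\cap\mathcal O\neq0$.* Let $b\in I\cap(\mathcal O\otimes F^{\rm ne})$ be nonzero of minimal degree in the $\Phi$'s, and suppose that this degree is positive. Let $m$ be maximal such that $b$ involves some $\Phi_{\alpha(-m-1)}$.

Take $\psi=c_{\xi,u'}$, with $u'$ as in Lemma 3.1(b). The functions $u_\alpha\psi$ are $d$-closed, and they vanish for $\alpha\notin S'$. Since $d\Phi^\alpha=\varphi^*_\alpha$, formula (3.2) shows that
$$\tilde\psi=\psi-\sum_{\alpha\in S'}\pm(u_\alpha\psi)\Phi^\alpha$$
lies in $A$. The element
$$\tilde\psi_{(m)}b=\sum_{\alpha\in S'}\pm\,c_{\xi,u_\alpha u'}\,\frac{\partial b}{\partial\Phi_{\alpha(-m-1)}}$$
lies in $I\cap(\mathcal O\otimes F^{\rm ne})$ and has smaller degree, so it is zero. This holds for all $\xi$, and (3.1) again gives a contradiction.

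*Step 3: $I$ contains functions generating the unit ideal of $\mathcal O_0$.* The second action of $t\mathfrak g[t]$ on $I\cap\mathcal O$ is locally nilpotent. Hence there is a nonzero $\psi\in I\cap\mathcal O_0$ of definite parity.

Let $U''$ be the $\mathfrak g$-module generated by $\psi$ under the first action. Under the second action, $\psi$ generates all the functions $c_{\xi,\psi}$, $\xi\in(U'')^*$. They lie in $I$, and by (3.1) they generate the unit ideal of $\mathcal O_0$. Odd functions are nilpotent. So there are even $\psi_1,\dots,\psi_r\in I\cap\mathcal O_0$ that generate the unit ideal. Being $d$-closed, they are $\mathfrak n$-invariant.

*Step 4.* The operators $\psi_{i(-1)}$ on $C(D)$ commute with each other and with $d$. Their Koszul complex $C(D)\otimes\bigwedge^\bullet\mathbb C^r$ is exact. Indeed, they preserve the PBW filtration of $D$, and they act on $\operatorname{gr}D=\mathcal S\otimes\mathcal O$ as multiplication by functions generating the unit ideal.

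This Koszul complex has finite length, and $H^j(D)=0$ for $j\ne0$ by Theorem 2.1. Therefore $H(D)\otimes\bigwedge^\bullet\mathbb C^r$ is exact as well. In particular
$$H(D)=\sum_i\psi_{i(-1)}H(D).$$
The classes of the $\psi_i$ lie in the ideal of $H(D)$ generated by $w$. So this ideal is $H(D)$, and (1.1) completes the proof. $\square$

### 3.3. The dual vacuum module

Let $\mathcal O'$ be the graded dual of $U(\mathfrak g[t])/\mathfrak gU(\mathfrak g[t])$. It is a $\mathfrak g[t]$-submodule of $\mathcal O$.

**Theorem 3.1.** *Let $V'\in\mathrm{KL}_k$ be isomorphic to $\mathcal O'$ as a graded $\mathfrak g[t]$-module. Then*
$$H(V')=\sum_nw_{(n)}H(V')$$
*for every nonzero $w\in W$ of definite parity.*

*Proof.* We first find a nonzero $\mathfrak g$-invariant functional $\iota$ on $\mathcal O_0$. The module $P=U(\mathfrak g)\otimes_{U(\mathfrak g_{\bar0})}\mathbb C$ is projective in the rigid tensor category $\mathcal F$, hence also injective. It embeds in a sum of copies of $\mathcal O_0$, and the embedding splits. Since $P$ maps onto $\mathbb C$, we obtain $\iota$. Extend $\iota$ by zero to the other graded components of $\mathcal O$.

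The formula $\pi(\psi)(X)=\iota(X\psi)$ defines a map of $\mathfrak g[t]$-modules $\pi:\mathcal O\to\mathcal O'$. Choose $\psi_0\in\mathcal O_0$ with $\iota(\psi_0)=1$. For $\psi\in\mathcal O'$ and $X\in U(t\mathfrak g[t])$, the component of degree $0$ of $X\psi$ is the constant $\pm\psi(X)$. Hence $\pi(\psi_0\psi)=\pm\psi$, and $\pi$ is surjective.

Thus $\pi$ induces a surjection of $\hat{\mathfrak g}$-modules $D\to V'$. By Theorem 2.1, $H(D)\to H(V')$ is a surjection of $W$-modules. Now apply Proposition 3.1. $\square$

## 4. The Jantzen Filtration and Simplicity

Let $R=\mathbb C[[s]]$ and $\mathbb K=\mathbb C((s))$. Denote by $V_R\subset V_{\mathbb K}$ and $W_R\subset W_{\mathbb K}$ the universal algebras of level $k+s$ over these rings. Note that $k+s\neq-h^\vee$ in $\mathbb K$, whatever $k$ is. In both algebras let $\varepsilon$ denote the coefficient of the vacuum vector. Define
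$$V^\#=\{y\in V_{\mathbb K}\mid\varepsilon(Xy)\in R\ \text{ for all }X\in U(\mathfrak g[t])\},$$
$$W^\#=\{y\in W_{\mathbb K}\mid\varepsilon(a_{(n)}y)\in R\ \text{ for all }a\in W_R,\ n\in\mathbb Z\}.$$

The *Jantzen filtrations* $V^i\subset V$ and $W^i\subset W$ are the images modulo $s$ of $V_R\cap s^iV^\#$ and $W_R\cap s^iW^\#$. The terms $V^1$ and $W^1$ are the maximal graded ideals. So $V/V^1=L_k(\mathfrak g)$, and $W_k(\mathfrak g,x,f):=W/W^1$ is the simple $W$-algebra.

The space $V^\#$ is a $\hat{\mathfrak g}$-module, by PBW. The Shapovalov determinants of $V^k(\mathfrak g)$ are nonzero polynomials in $k$. Hence $\bigcap_iV^i=0$, and $y\mapsto(X\mapsto\varepsilon(Xy))$ identifies $V^\#$ with $\mathcal O'\otimes R$ as a $\mathfrak g[t]$-module. Thus Theorem 3.1 applies to $V'=V^\#/sV^\#$.

**Theorem 4.1.** *There is an integer $\nu\ge0$ such that $H(V^\#)=s^{-\nu}W^\#$. Consequently*
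$$H(V^i)=W\quad(0\le i\le\nu),\qquad H(V^{\nu+i})=W^i\quad(i\ge0).$$

*Proof.* *Step 1: the module $\Lambda=H(V^\#)$.* Every graded subquotient of $V_{\mathbb K}/s^aV_R$ is a union of modules having finite filtrations with quotients in $\mathrm{KL}_k$. By Theorem 2.1 its cohomology is concentrated in degree $0$. The same is true for $V_R$, by Proposition 1.1.

So if $P\subset V_{\mathbb K}$ is a graded submodule containing some $s^aV_R$, then $H^j(P)=0$ for $j\ne0$, and $H(P)\subset W_{\mathbb K}$. Moreover, $P\mapsto H(P)$ preserves sums and intersections. In particular $\Lambda$ is a $W_R$-submodule of $W_{\mathbb K}$ containing $W_R$, and
$$\Lambda/s\Lambda=H(V'),\qquad H(V^i)=\text{the image of }W_R\cap s^i\Lambda\text{ in }W.\tag{4.1}$$

By (4.1), $|0\rangle\in H(V^i)$ if and only if $s^{-i}|0\rangle\in\Lambda$. The lowest degree of $V^i$ tends to infinity with $i$. By Lemma 2.1, $H(V^i)$ embeds in $H_0(\mathfrak a,V^i)$, which is a quotient of $H_0(\mathfrak a_{\bar0},V^i)$. So Lemma 2.3(a) gives $|0\rangle\notin H(V^i)$ for large $i$.

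Hence $\Lambda\cap\mathbb K|0\rangle=s^{-\nu}R|0\rangle$ for some $\nu\ge0$. Put $\Lambda'=s^\nu\Lambda$. It is a graded $W_R$-module with $\varepsilon(\Lambda')=R$, so $\Lambda'\subset W^\#$. We must prove equality.

*Step 2: reduction to quasi-primary vectors.* The Sugawara operators $L^{\mathfrak g}_0,L^{\mathfrak g}_{\pm1}$ act on $V_{\mathbb K}$ by derivations of $\hat{\mathfrak g}$ and are killed by $\varepsilon$. So they preserve $V_R$ and $V^\#$. The other terms of $L'_0,L'_{\pm1}$ are modes of currents and ghosts. Hence $W_R$ and $\Lambda'$ are stable under $L'_0,L'_{\pm1}$.

By Lemma 1.1, $\varepsilon$ vanishes on the images of $L'_0,L'_{\pm1}$. The formulas for the commutators of these operators with $Y(a,z)$ then show that $W^\#$ is stable too. Also by Lemma 1.1, each stable submodule $P\subset W_{\mathbb K}$ decomposes as
$$P=P[0]\oplus\bigoplus_{n>0,\ j\ge0}\partial^j\mathrm{Pr}_n(P),\qquad\mathrm{Pr}_n(P)=P[n]\cap\ker L'_1.\tag{4.2}$$

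For $a\in W_{\mathbb K}[n]$ and $y\in W_{\mathbb K}[n']$, write $\varepsilon(Y(a,z)y)=B(a,y)z^{-n-n'}$. The form $B$ is even, and
$$B(a,\partial y)=-B(\partial a,y)=(n+n')B(a,y).$$
If $L'_1a=L'_1y=0$, then $0=\varepsilon([L'_1,Y(a,z)]y)$ gives $(n-n')B(a,y)=0$. Therefore
$$\mathrm{Pr}_n(W^\#)=\{y\in\mathrm{Pr}_n(W_{\mathbb K})\mid B(\mathrm{Pr}_n(W_R),y)\subset R\}.\tag{4.3}$$

*Step 3: the pairing is perfect.* Let $n>0$, and let $w\in\mathrm{Pr}_n(W_R)$ be of definite parity with nonzero image in $W$. By Theorem 3.1, the images of the modes of $w$ span $\Lambda'/s\Lambda'\cong H(V')$. Since $\varepsilon(\Lambda')=R$, some $\varepsilon(w_{(j)}y)$ with $y\in\Lambda'$ is a unit. By (4.2) and the properties of $B$, there is $y\in\mathrm{Pr}_n(\Lambda')$ for which $B(w,y)$ is a unit.

Hence the map
$$\mathrm{Pr}_n(\Lambda')\longrightarrow\operatorname{Hom}_R(\mathrm{Pr}_n(W_R),R)$$
defined by $B$ is surjective modulo $s$. By Nakayama's lemma it is surjective. Its extension to $\mathrm{Pr}_n(W_{\mathbb K})$ is then a surjection between $\mathbb K$-spaces of the same finite dimension, so it is bijective.

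By (4.3), $\mathrm{Pr}_n(\Lambda')=\mathrm{Pr}_n(W^\#)$. Both $\Lambda'[0]$ and $W^\#[0]$ equal $R|0\rangle$. So (4.2) gives $\Lambda'=W^\#$. The remaining assertions follow from (4.1) and $W_R\subset W^\#$. $\square$

**Theorem 4.2.** *Let $\mathfrak g$ be a basic simple Lie superalgebra, $(x,f)$ a good pair and $k\in\mathbb C$.*

(a) *One has $H^j(L_k(\mathfrak g))=0$ for $j\neq0$, and $H^0(L_k(\mathfrak g))$ is either zero or isomorphic to the simple vertex algebra $W_k(\mathfrak g,x,f)$.*

(b) *In all cases $W_k(\mathfrak g,x,f)\cong H(V/V^{\nu+1})$, and its character is given by (2.6) with $M=V/V^{\nu+1}$.*

*Proof.* By Theorem 2.1, $H(V/V^i)=W/H(V^i)$ and the other cohomology vanishes. By Theorem 4.1, $H(V^1)=W$ if $\nu>0$, while $H(V^{\nu+1})=W^1$ for every $\nu$. $\square$

**Corollary 4.1.** *If $V^k(\mathfrak g)$ is simple, then $W^k(\mathfrak g,x,f)$ is simple for every good pair.*

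**Remark 4.1.** Let $\mathfrak g$ be a Lie algebra, and let $X$ be the associated variety of $L_k(\mathfrak g)$. By [A4], $H(L_k(\mathfrak g))\neq0$ exactly when $f\in X$, and its associated variety is the intersection of $X$ with the Slodowy slice at $f$. By Theorem 4.2, for $f\in X$ this intersection is the associated variety of the simple $W$-algebra.

## 5. The Case of Lie Algebras

Let $\mathfrak g$ be a simple Lie algebra. For an integral weight $\mu$, let $\chi_\mu$ be the virtual character given by the Weyl formula. Let $\Xi_k$ be the set of triples $(r,n,\beta)$, where $r,n\ge1$ are integers and $\beta$ is a weight of the adjoint representation, counted with multiplicity, such that
$$n(k+h^\vee)+(\rho|\beta)=\tfrac r2(\beta|\beta).$$
The determinant formula for the vacuum module [GK] says that
$$\sum_{i\ge1}\operatorname{ch}V^i=\operatorname{ch}V\cdot\sum_{(r,n,\beta)\in\Xi_k}q^{rn}\chi_{-r\beta}.\tag{5.1}$$
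Put
$$\Theta_k=\sum_{(r,n,\beta)\in\Xi_k}q^{rn}\operatorname{sp}\chi_{-r\beta}.$$

**Theorem 5.1.** *The integer $\nu$ is the constant term of $\Theta_k$, and*
$$\sum_{i\ge1}\operatorname{ch}W^i=(\Theta_k-\nu)\operatorname{ch}W.$$
*In particular, $W^k(\mathfrak g,x,f)$ is simple if and only if $\Theta_k$ is constant.*

*Proof.* Here $\mathcal N(V)=1$. Theorem 2.2 for $V/V^i$, together with exactness, gives
$$\operatorname{ch}H(V^i)=\operatorname{sp}\mathcal N(V^i)\operatorname{ch}W.$$
By Lemma 2.3(b), the specialization commutes with summation over $i$. So (5.1) gives $\sum_{i\ge1}\operatorname{ch}H(V^i)=\Theta_k\operatorname{ch}W$.

By Theorem 4.1 the left-hand side equals $\nu\operatorname{ch}W+\sum_{i\ge1}\operatorname{ch}W^i$. The last sum contains only positive powers of $q$, and it vanishes exactly when $W^1=0$. $\square$

**Example 5.1.** Let $\mathfrak g=s\ell_2$, $f\neq0$, and $k+2=p\in\mathbb Z_{\ge2}$. Then
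$$(1-q)\Theta_k=\sum_{n\ge1}\Big(q^{(np-1)(n-1)}-q^{(np-1)(n+1)+1}+q^{(np+1)(n+1)}-q^{(np+1)(n-1)+1}\Big).$$
The sum telescopes to $1-q$, so $\Theta_k=1$ and $\nu=1$. We recover two known facts: the integrable vacuum module has zero reduction, and the universal Virasoro vertex algebra of central charge $1-6(p-1)^2/p$ is simple. In particular, the shift in Theorem 4.1 does occur.
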